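\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,parskip}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\E{\mathbb{E}}
\newcommand\Prb{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathrm{i}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cX{\mathcal{X}}
\newcommand\lab{\mathbf{l}}
\newcommand\Err{\mathrm{Err}}
\newcommand\wt{\mathrm{wt}}
\newcommand\re{\operatorname{Re}}

\title{Almost all graphs are determined by the edge counts of their induced subgraphs, and by their Tutte polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph $G$ and a uniformly random set $S$ of $k$ vertices, consider the distribution of the number $e(S)$ of edges
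induced by $S$. We show that almost every graph is determined up to isomorphism by these distributions, as $k$ varies.
The same argument shows that almost every graph is determined by its Tutte polynomial, which proves a conjecture of
Bollob\'as, Pebody and Riordan from 2000.
\end{abstract}

\section{Introduction}

Let $G=G_{n,1/2}$ be a uniformly random graph on $V=[n]$. For $S\subseteq V$ let $e(S)$ be the number of edges of $G[S]$,
and let $N_G(k,z)$ be the number of $k$-sets $S$ with $e(S)=z$. Balister, Powierski, Scott and Tan~\cite{BPST} proved a local
limit theorem for $N_G(k,\cdot)$ when $k/n$ is bounded away from $0$ and $1$. Its main term depends on $G$ only through
the number of edges. Here we ask how much the exact counts remember about the graph, and we show that they remember
everything. We write w.h.p.\ for `with probability $1-o(1)$'.

\begin{theorem}\label{thm:counts}
W.h.p., every graph $G'$ on $n$ vertices with $N_{G'}(k,z)=N_G(k,z)$ for all $z$ and all $k\ge n-n^{0.85}$ is isomorphic to $G$.
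\end{theorem}

The Tutte polynomial counts vertex partitions by their number of parts and of internal edges. Partitions into one large
set $S$ and some singletons contribute the numbers $N_G(k,z)$, and our argument is stable enough to treat all other
partitions as an error term. This gives our main result.

\begin{theorem}\label{thm:tutte}
W.h.p., every graph $G'$ on $n$ vertices with the same Tutte polynomial as $G$ is isomorphic to $G$.
\end{theorem}

Almost all graphs are asymmetric~\cite{ER}, so both theorems also hold for a uniformly random unlabelled graph. In
Theorem~\ref{thm:tutte} one may allow $G'$ to be any multigraph without isolated vertices: the Tutte polynomial determines
the rank of the cycle matroid and whether it is simple and connected~\cite{BO}, so such a $G'$ is a graph on $n$ vertices.

The proof looks at the Fourier transform of the counts at frequencies close to $\pi$. For a local limit theorem one needs
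this to be small. We show that its terms behave like nearly orthogonal vectors, so that individual groups of terms can be
detected by taking inner products. We weight the sets $S$ so that a typical one omits roughly the $t$ vertices of lowest degree.
Vertices near this cut-off form a \emph{window}, and the weight of any other vertex decays with its distance from the window.
If the graph near the window is known, then the remaining vertices and edges can be read off in order of decreasing
weight. This lets us move the window to a larger $t$, and after boundedly many moves we can read the whole graph.

The main difficulty is to find a new vertex, since there are exponentially many candidates for its neighbourhood in the
window, while one inner product is only polynomially reliable. We run one test for each vertex in a large set of
\emph{helpers}, and use entropy to show that no candidate can fool many of these tests.

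Section~\ref{sec:transform} sets up the transform, Section~\ref{sec:cancel} proves the orthogonality estimates, and
Section~\ref{sec:recon} carries out the reconstruction.

\subsection{Discussion}

Bollob\'as, Pebody and Riordan~\cite{BPR} conjectured that almost all graphs are determined by their Tutte polynomial, and
even by their chromatic polynomial. No connectivity assumption suffices for this: they also gave a simple construction of
non-isomorphic graphs of arbitrarily high connectivity with the same Tutte polynomial, extending work of Tutte and of Brylawski.
Uniqueness is known for various structured families (see~\cite{dMN,Noy}). In the other direction, Makowsky and
Rakita~\cite{MR} showed that the independence polynomial, among others, determines almost no graphs, and they record the
Tutte case as open. There are also non-isomorphic graphs that share both their Tutte polynomial and all the numbers
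$N_G(k,z)$~\cite{KNSV}. Recently Xiang~\cite{Xiang} proved, by arithmetic methods unrelated to ours, that almost all graphs are
determined by their generalized spectrum.

Theorem~\ref{thm:counts} is also a reconstruction result. M\"uller~\cite{Mul} and Bollob\'as~\cite{Bol} showed that almost
every graph is determined by its vertex-deleted subgraphs. We use more subgraphs, but only their orders and sizes.

Several of our tools are borrowed. Identifying vertices by their neighbours among the vertices of extreme degree goes
back to Babai, Erd\H os and Selkow~\cite{BES}. Fourier transforms of edge and subgraph counts are central
in~\cite{GK,KSSS}. We use the cavity method and the Hubbard--Stratonovich transform from spin glass theory
(see~\cite{Tal}), and symmetric chains~\cite{BTK} as in Littlewood--Offord theory. The entropy step rests on the principle,
familiar from Raz's parallel repetition theorem~\cite{Raz}, that mild conditioning barely affects a random coordinate.

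Our proof does not give an efficient algorithm, and it does not apply to the chromatic polynomial, for which the
conjecture of~\cite{BPR} remains open. It would also be interesting to know whether the values of $k$ considered
in~\cite{BPST} are enough in Theorem~\ref{thm:counts}.

\section{The transform of the edge counts}\label{sec:transform}

We fix the constants
\[
 \eps=10^{-4},\quad b=10^6,\quad \kappa=\eps/(4b),\quad \gamma=\kappa/100,\quad j=\lceil100b/\kappa\rceil,\quad k_0=\lceil100/\gamma\rceil .
\]
A quantity is \emph{negligible} if it is $n^{-\omega(1)}$. Put $J_{uv}=\frac12$ for edges, $J_{uv}=-\frac12$ for non-edges and
$J_{vv}=0$, and write $J_U$ for the restriction of this matrix to $U\times U$. Let
\[
 J(v,S)=\sum_{u\in S}J_{uv},\qquad J(S)=e(S)-\tfrac12\tbinom{|S|}2 .
\]
For a vector $r$ we write $r(S)$ for the sum of its entries indexed by $S$. The letter $T$ always denotes $V\setminus S$.
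Set $D=\sqrt{n\log n/2}$ and call $\xi_v=-J(v,V)/D$ the \emph{height} of $v$. Thus low degree means large height, and about
$n^{1-x^2}$ vertices have height at least $x\in(0,1)$.

\subsection{The window}

Until the final proof we fix $a\in[0.4,0.995]$. Let $w$ be the expected size of $C_1=\{v:|\xi_v-a|\le1/\log n\}$, and put
\[
 t=n^{1-a^2},\quad t^+=tn^{5/b},\quad R=\sqrt t\,n^{4/b},\quad y=\frac{w}{\sqrt{\log n}},\quad m=t^2\min\{\sqrt n,t^{3/2}\}\,n^{-5/b}.
\]
Then $w=tn^{o(1)}$ and $n^{0.009}\le t\le n^{0.84}$. Define $\Delta\in(0,1/b)$ by $1-(a-\Delta)^2-b\Delta=-\kappa$, and let
$p_0=n^{-b\Delta}$ and $p_1=p_0n^{-\eps}$. Partition $V$ into
\[
 F=\{v:\xi_v>a+\Delta\},\qquad W=\{v:|\xi_v-a|\le\Delta\},\qquad B=\{v:\xi_v<a-\Delta\}.
\]
We call $W$ the \emph{window}. We also need the sets $C\subseteq W\subseteq K$ given by
\[
 C=\Big\{v:|\xi_v-a|\le\frac{10\log\log n}{b\log n}\Big\},\qquad K=\{v:\xi_v\ge a-2/b\}.
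\]
Let $h_v=J(v,B)$. The \emph{activity} of $v$ is $\lambda_v=n^{-b|a-\xi_v|}$ if $v\in W$, and $\lambda_v=n^{-b|a+h_v/D|}$
otherwise. Let
\[
 H^+=\{u\in B:p_1\le\lambda_u\le p_1(1+n^{-2\gamma})\}.
\]
Choose $Z\subseteq H^+$ of size $2j+1$ uniformly at random, and regard it as part of $G$. The \emph{helpers} are the vertices
of $H=H^+\setminus Z$, and $M=|H|$. The \emph{$K$-data} of $G$ consists of $K$, $G[K]$, the degrees of the vertices of $K$,
and~$Z$.

Every set can be written uniquely as $S=(B\triangle X)\cup I$ with $X=X(S)\subseteq V\setminus W$ and $I\subseteq W$.
We put $\lambda_X=\prod_{v\in X}\lambda_v$, and $\lambda(\cA)=\sum_{X\in\cA}\lambda_X$ for a family $\cA$.

For $\eta\in[0,1]^2$ let $\beta=(b\log n+\eta_1)/D$, and note that $\beta R\le n^{-0.07}$. Give $S$ the weight
$\exp(\beta\cE(S)+\eta_2|S|)$, where $\cE(S)=J(S)+aD|S|$. Let $\bar\mu_\eta$ be the corresponding probability measure. We
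shall normalise instead by
\[
 \Xi_\eta=\sum_{I\subseteq W}\exp\Big(\beta\cE(B\cup I)+\eta_2|B\cup I|-\beta\sum_{z\in Z}J(z,I)\Big),
\]
and we write $\mu_\eta(S)$ for the weight of $S$ divided by $\Xi_\eta$. The point of this choice is that $\Xi_\eta$ is
determined by the $K$-data and $e(G)$, and does not involve the edges between $Z$ and $W$.

Call $G$ \emph{typical} if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item All $|\xi_v|\le1+\eps/10$, and the number of heights in any interval is between half and twice its expectation, up to
an additive error $\log^{20}n$.
\item $\|J\|\le10\sqrt n$, and $\|J_U\|\le\sqrt{|U|}\log n$ for all $U$.
\item $|J(v,U)|\le(\sqrt{|U|}+1)\log^{30}n$ for all $v$ and all $U=\{u:\xi_u\ge x\}$ with $|U|\le n^{0.9}$.
\item For all $v$ and $\eta$, and for $Y(S)$ equal to either $J(v,T)$ or $J(v,S\cap C)$,
\[
 \sum_{|T|\le t^+}\bar\mu_\eta(S)\exp\big(Y(S)^2/10t^+\big)\le n^7.
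\]
\end{enumerate}

We first note some consequences of (T1)--(T3). We have $h_v=J(v,V)+O(R)$ and $H^+\subseteq K$. Counting heights gives
\begin{gather}
 |K|\le tn^{4/b},\quad |C|\le w\log n,\quad |W|p_0=n^{-\kappa+o(1)},\quad M\ge n^{5\kappa/2}|W|,\quad p_1^{-1}\le tn^{\eps+3/b},\label{eq:sizes}\\
 \sum_{v\notin W}\lambda_v\le n^{-\kappa+o(1)},\qquad\sum_v\sqrt{\lambda_v}=O(w),\qquad\sum_{v\notin C}\sqrt{\lambda_v}=o(w).\label{eq:sums}
\end{gather}
Also $|J(v,U)|\le R$ for $U\in\{F,W,C,K\}$. Comparing $H$ with an interval of heights, and using (T2) for the second bound,
we get
\begin{equation}\label{eq:H}
 |J(v,H)|\le Mn^{-0.004},\qquad \sum_{c\in C}|J(c,H')|\le R|H'|\quad\text{if }H'\subseteq H\text{ and }|H'|=\Omega(M).
\end{equation}
Let $\alpha_v(0),\alpha_v(1)>0$ satisfy $\alpha_v(0)^2+\alpha_v(1)^2=1$ and
$\alpha_v(1)^2/\alpha_v(0)^2=e^{\beta(J(v,V)+aD)+\eta_2}$. The smaller of the two is $\Theta(\sqrt{\lambda_v})$. Since
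$J(S)=J(V)-\sum_{v\in T}J(v,V)+J(T)$,
\begin{equation}\label{eq:product}
 \bar\mu_\eta(S)=c_\eta\,e^{\beta J(T)}\prod_v\alpha_v(1_{v\in S})^2 .
\end{equation}
By (T2), $\beta|J(T)|\le tn^{-0.07}$ when $|T|\le2t^+$, and hence $c_\eta\le2\exp(tn^{-0.07})$. For larger $T$ we have
$\beta|J(T)|=O(|T|\sqrt{\log n})$, while by \eqref{eq:sums} the products $\prod_v\alpha_v$ over the sets with $|T|=q>t^+$ sum
to at most $n^{-2q/b}$. So
\begin{equation}\label{eq:tail}
 \sum_{|T|>t^+}e^{|T|}\sqrt{\bar\mu_\eta(S)}\le e^{-t^+}.
\end{equation}
We will add or omit sets with $|T|>t^+$ without comment.

\begin{lemma}\label{lem:typical}
W.h.p.\ $G$ is typical.
\end{lemma}
\begin{proof}
For (T1), split $V$ into $\log^{10}n$ equal blocks. Given the edges inside a block, the degrees of its vertices are
independent, and w.h.p.\ their point probabilities in the relevant range change only by a factor $1+o(1)$. Now apply the
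Chernoff bound. Property (T2) is the usual net argument. For (T3), the set $U\setminus\{v\}$ differs from a set defined by a degree
threshold in $G-v$ only within one degree class, which has size at most $\sqrt{|U|}+\log^{21}n$. Hoeffding's inequality applies
to the latter set.

For (T4), it suffices to treat $\eta\in(n^{-1}\Z)^2$, with a constant factor to spare. Let $C_v\subseteq C$ consist of those
$u\ne v$ whose degree in $G-v$ forces $u\in C$. Then $|C\setminus C_v|\le\sqrt t\,n^{o(1)}$, so we may replace $C$ by $C_v$. Let
$\mu'$ be the measure defined like $\bar\mu_\eta$ for $G-v$. It is independent of the edges at $v$, and it satisfies
\eqref{eq:tail}. Each fixed set with $|T|\le t^+$ has $\E\exp(Y^2/t^+)\le2$ over these edges. So, with probability $1-O(n^{-5})$,
the $\mu'$-mean of $\exp(Y^2/t^+)1_{|T|\le t^+}$ is at most $n^5$ for both choices of $Y$. The law of $S\setminus\{v\}$ under $\bar\mu_\eta$
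has density proportional to $1+Ae^{-\beta J(v,T)}$ with respect to $\mu'$, for some $A>0$. This density is therefore at most
$2e^{\beta|J(v,T)|}$, and (T4) follows by Cauchy--Schwarz as $\beta^2t^+=o(1)$.
\end{proof}

Call $S$ \emph{good} if $|T|\le t^+$ and $|J(v,T)|,|J(v,S\cap C)|\le R$ for all $v$. In a typical graph the sets that are not good have
negligible total weight, even after multiplying by boundedly many factors $e^{O(\beta|Y(S)|)}$ with $Y$ as in (T4). We discard them from sums of weights
as needed. In a good set, moving a vertex $v$ to its less likely side multiplies the weight by $\Theta(\lambda_v)$. It follows that
$\mu_\eta=(1+o(1))\bar\mu_\eta$, and that
\begin{equation}\label{eq:mass}
 \mu_\eta(X(S)=X)=\Theta(\lambda_X)\quad\text{for }|X|\le j,\qquad\mu_\eta(|X(S)|>j)\le n^{-90b}.
\end{equation}

\subsection{The transform}

Let $\delta_0>0$ be small in terms of $b$, with $\delta_0/\pi$ irrational. Let $\psi\ge0$ be a smooth bump function supported
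very close to $\pi-\delta_0$. We make the support so short that every sum $\sum\pm\theta_i$ of at most $8k_0$ of its points, with
unequal numbers of the two signs, is bounded away from $2\pi\Z$.

Let $\Omega$ be the finite probability space of triples $\ell=(\eta,\theta,\omega)$ with independent coordinates, where $\eta$
is uniform on $(n^{-1}\Z)^2\cap[0,1]^2$, $\omega$ is uniform on $(\pi/n)\Z$ modulo $2\pi$, and $\theta\in2\pi n^{-3}\Z$ has probability
proportional to $\psi(\theta)$. Inner products and norms are those of $L^2(\Omega)$. Put $\zeta=\beta/2+\ii\theta$ and
\[
 f_S(\ell)=\sqrt{\mu_\eta(S)}\,e^{\ii\theta J(S)+\ii\omega|S|},\qquad \widehat\cA=\sum_{S:X(S)\in\cA}f_S .
\]
Given $\Xi_\eta$, the numbers $N_G(k,z)$ determine $\sum_Sf_S$. With $\nu(S)=\E_\eta\mu_\eta(S)$, Cauchy--Schwarz and the
smoothness of $\psi$ give
\begin{equation}\label{eq:kernel}
 |\langle f_S,f_{S'}\rangle|=O\Big(1_{|S|=|S'|}\sqrt{\nu(S)\nu(S')}\,\big(1+|J(S)-J(S')|\big)^{-2}\Big).
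\end{equation}

We will often resample the edges between one vertex and $C$. Call a random vector $x\in\R^C$ \emph{fair} if its entries are
independent, at most $y$ of them are identically zero, the others take the values $\pm\frac12$, and $\sum_c|\E x_c|\le R$.
The next lemma says that $\nu$ is spread over at least $m$ values of $(|S|,e(S))$.

\begin{lemma}\label{lem:spread}
Let $G$ be typical and $x$ fair, and let $q(S)\in\{0,1\}$ depend only on $S\setminus C$. Let $E(S)=J(S)\pm x(S)+E_0(S)$, where
the function $E_0$ is fixed and varies by $O(R)$ over the good sets with $q(S)=1$. Let $\Pi$ be the maximum over $i$ and $E$ of
\[
 \sum\big\{q(S)\nu(S)e^{O(\beta|x(S)|)}:S\text{ good},\ |S|=i,\ |E(S)-E|\le1\big\}.
\]
Then for each fixed $p$, $(\E\Pi^p)^{1/p}$ is at most $\mu(q)/m$ plus a negligible term, where $\mu(q)=\max_\eta\mu_\eta(q=1)$.
\end{lemma}
\begin{proof}
We omit negligible terms, and in the first two steps we allow $2R$ in the definition of a good set. A \emph{cell} is a
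collection of good sets with a given size and with $\cE(S)$ in a given interval of length $D$.

\emph{Step 1: one value of $\eta$.} Let $U_1$ and $U_2$ be the sets of vertices with $\xi_v-a$, respectively $a-\xi_v$, in
$[0.9,1]/\log n$. Both have size $\Theta(w)$. Condition on $S$ outside $U=U_1\cup U_2$. By \eqref{eq:product}, the indicator
$\sigma$ of $T\cap U$ has a product law tilted by $\exp(\frac12\sigma^{\mathsf T}N\sigma+\langle u,\sigma\rangle)$. Here we may take
$N=\beta(J_U+\|J_U\|\mathrm{Id})\succeq0$, and then $\|N\|=o(1)$ and $\|u\|_2^2=o(w)$ by (T2). Given $\sigma$, draw a Gaussian vector $g$
with mean $N\sigma$ and covariance $N$. Then $\|g\|_2^2=o(w)$ except with negligible probability. Given $g$, the entries of $\sigma$
are independent, with tilts $u_v+g_v$, so all but $o(w)$ of them have odds $\Theta(1)$. After further conditioning we may therefore
assume that $\Theta(w)$ entries in each $U_i$ are independent fair coins, and that the others are fixed.

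Decompose each of these two cubes into symmetric chains~\cite{BTK}. We have the identity
\[
 J(S')-J(S)=\tfrac12\sum_v(1_{v\in S'}-1_{v\in S})\big(J(v,S)+J(v,S')\big).
\]
So between two good sets, each vertex added from $U_1$ lowers $\cE$, and each vertex added from $U_2$ raises $\cE$, by between
$0.8D/\log n$ and $1.1D/\log n$. Hence a product of two chains meets a cell in $O(\log n)$ sets, and
$\mu_\eta(\text{cell},\,q=1)\le n^{o(1)}\mu(q)/t$. Similarly, any unit linear combination of $\cE/D$ and $|S|$ is monotone along
the chains of one of the two cubes, with steps $\Omega(1/\log n)$. Its variance is thus at least $tn^{-o(1)}$.

\emph{Step 2: averaging over $\eta$.} Let $\Lambda(\eta)$ be the logarithm of the total weight. Its Hessian is the covariance
matrix of $(\cE/D,|S|)$, so it is at least $tn^{-o(1)}\mathrm{Id}$. On a fixed cell this pair is within $O(1)$ of a fixed point $P$.
So, up to a bounded factor, $\mu_\eta(\text{cell},\,q=1)$ is proportional to $\exp(\langle\eta,P\rangle-\Lambda(\eta))$. By strong
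concavity its average is at most $n^{o(1)}/t$ times its maximum. Thus $\nu(\text{cell},\,q=1)\le n^{o(1)}\mu(q)/t^2$.

\emph{Step 3: shorter intervals.} Let $L=R+n^{1/2+1/b}/t$. By (T1), for each $1\le i\le D/(20L\log n)$ there is a vertex $u_i\in C$ with
$(a-\xi_{u_i})D\in[10iL,10iL+L]$. Consider the good sets of a given size with $\cE$ in a given interval of length $L$.
Switching the status of $u_i$ preserves $q$, changes $\nu$ by a bounded factor, and changes $(|S|,\cE)$ by $\pm(1,10iL+\rho)$ with
$|\rho|\le2L$. The images for different $i$ are disjoint, and they all lie in $O(1)$ cells. So the sets considered have
$q\nu$-measure at most $n^{o(1)}L\mu(q)/(t^2\sqrt n)$.

\emph{Step 4: single values.} We may assume $p\ge3/\gamma$. Fix $i$ and $E$, and expand the $p$th moment of the sum over tuples
$S_1,\dots,S_p$. We may restrict to $|x(S_l)|\le2R$, so that each $J(S_l)$ lies in a fixed interval of length $O(R)$. By
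\eqref{eq:product}, apart from tuples of negligible weight, each $S_l$ contains $\Omega(w)$ vertices of $C$ lying in no other set of the
tuple. The $p$ conditions $|E(S_l)-E|\le1$ then hold with probability $O(w^{-p/2})$. Apply Step 3 and sum over the $O(n^3)$ integer choices of
$i$ and $E$. This suffices, as $n^{\gamma+o(1)}L/(t^{5/2}\sqrt n)\le1/m$.
\end{proof}

We use this lemma in one way only. Let $e_S$, for good $S$ with $q(S)=1$, be vectors that satisfy \eqref{eq:kernel} with $E(S)$ in
place of $J(S)$, and with $\nu(S)e^{O(\beta|x(S)|)}$ in place of $\nu(S)$. The Schur test for their Gram matrix gives
\begin{equation}\label{eq:bessel}
 \sum_S|\langle\phi,e_S\rangle|^2=O(\Pi)\|\phi\|^2\qquad\text{for all }\phi\in L^2(\Omega).
\end{equation}

\section{Square-root cancellation}\label{sec:cancel}

The sets $K$ and $C$ depend on $G$, so we need the following device in order to average over edges inside $K$. Fix a set $Q$ of
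bounded size. For $K_0\subseteq V$, reveal all edges not inside $K_0\cup Q$. Call the outcome \emph{viable} if it extends to a
typical graph $G_*$ with $K=K_0$, which we call a \emph{witness}. Then
\begin{equation}\label{eq:viable}
 \sum_{K_0}\Prb(\text{the outcome for $K_0$ is viable})\le e^{o(w)}.
\end{equation}
Indeed, given a viable outcome, with probability at least $\frac12$ all degrees are within $O(R)$ of those in $G_*$, and then
$|K\triangle K_0|\le w/\log^2n$. Each graph satisfies this inequality for only $e^{o(w)}$ sets $K_0$.

Every typical extension with $K=K_0$ also has degrees within $O(R)$ of those of the witness. Its activities therefore agree with those of the witness
up to factors $1+o(1)$, its sets $C$ and $C_1$ agree up to $o(y)$ vertices, and its weights and $\Xi_\eta$ agree up to factors $e^{o(w)}$.

\subsection{A pairing rule}

We now show that, after averaging over one fair vector, products of the $f_S$ cancel unless the sets coincide in pairs.
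For later use we include vectors $\rho_1,\dots,\rho_{2j+1}\in\{\pm\frac12\}^C$, which play the role of extra vertices.

A \emph{pattern} consists of a set $C'\subseteq C$ with $|C\setminus C'|\le3y$, a number $s\le4k_0$, an equivalence relation on $[s]$, and for
each $i\in[s]$ the following: a sign $\epsilon_i$, a point $\ell_i\in\Omega$, a set $O_i\subseteq V\setminus C'$ omitting at most $t^+$ vertices of
$V\setminus C'$, and a set $P_i\subseteq[2j+1]$. It is \emph{paired} if $[s]$ can be split into pairs of equivalent indices with opposite signs
and equal $(O_i,P_i)$. Define
\[
 \Err(\rho)=\sum_{\text{unpaired patterns}}\bigg|\E_x\sum_{I_1,\dots,I_s\subseteq C'}\ \prod_{i=1}^s
 \Big[f_{O_i\cup I_i}(\ell_i)\exp\Big(\zeta_ix(I_i)-\zeta_i\sum_{p\in P_i}\rho_p(I_i)\Big)\Big]^{\epsilon_i}\bigg|.
\]
Here $x$ is uniform on $\{\pm\frac12\}^{C'}$, the inner sum is over tuples in which $I_i=I_{i'}$ exactly when $i$ and $i'$ are equivalent, and
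$[\cdot]^-$ denotes the complex conjugate.

\begin{lemma}\label{lem:pairing}
There is $c_1>0$ such that w.h.p.\ $\E_\rho\Err(\rho)\le e^{-c_1w}$, where $\rho$ is uniform.
\end{lemma}
\begin{proof}
To each choice of $(O_i)$ attach a bounded set $Q$ meeting every non-empty $O_i\triangle O_{i'}$. We bound the expected contribution of
each $Q$ on the event that $G$ is typical. By \eqref{eq:viable} we may fix a viable outcome, and we take $C_1$ and the $\alpha_v$ from the witness.

There are $e^{o(w)}$ possibilities for $C'$. Apart from the normalisation, $f_S$ is the product of $\exp(\zeta J(S\cap(K_0\cup Q)))$ and a
revealed factor. By \eqref{eq:product}, the normalised revealed factor has modulus at most $e^{o(w)}\prod_v\alpha_v(1_{v\in S})$. By \eqref{eq:sums}, the parts of
these products outside $C'$ sum to $e^{o(w)}$ over all $(O_i)$. So it is enough to fix an unpaired pattern, divide out these parts, and show that its term
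has mean square $e^{-\Omega(w)}$ over $\rho$ and the unrevealed edges.

Expanding the square gives two halves of $s$ indices each, with independent vectors $x$ and $x'$. There are $s$ signs of each kind. Each vertex
$c$ has a \emph{type} $\sigma_c\in\{0,1\}^{2s}$, recording which of the sets contain it. Write $[\sigma,\sigma']=\sum_i\epsilon_i\sigma_i\sigma'_i$.
Each independent random variable $Y=\pm\frac12$ enters through one factor
\[
 \exp\Big(\pm Y\sum_i(\beta_i/2+\ii\epsilon_i\theta_i)\sigma_{c,i}\sigma'_i\Big).
\]
For an edge $cv$ we have $\sigma'=\sigma_v$. For the $c$th entry of $x$ or $x'$, $\sigma'$ is the indicator of the corresponding half. For the $c$th entry of
$\rho_p$ it is the indicator of $\{i:p\in P_i\}$. The mean of this factor has modulus at most $e^{O(\beta^2)}$, and at most $1-\Omega(1)$ if
$[\sigma_c,\sigma']\ne0$, by the choice of $\psi$. The factors $e^{O(\beta^2)}$ multiply to $e^{o(w)}$. We now take absolute values and sum over the types of
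the vertices of $C'$.

Let $\mathcal P$ be the set of types used by at least $y$ vertices of $C'$. If $[\sigma,\sigma']\ne0$ for some $\sigma,\sigma'\in\mathcal P$, possibly equal,
we gain a factor $e^{-\Omega(y^2)}$, which beats the number of terms. So assume that $[\cdot,\cdot]$ vanishes on the real span of $\mathcal P$. At a cost of
$e^{o(w)}$ we fix $\mathcal P$, the $O(y)$ vertices with other types, and their types. The span projects injectively to the positive coordinates, and also
to the negative ones. By Cauchy--Schwarz, each remaining vertex $c$ contributes a factor
\[
 \sum_{\sigma\in\mathcal P}\prod_i\alpha_{c,i}(\sigma_i)\le1,
\]
where $\alpha_{c,i}$ is $\alpha_c$ at the point $\ell_i$. It suffices to improve this to $1-\Omega(1)$ for $c\in C_1$, where all $\alpha_{c,i}(\cdot)=\Omega(1)$.

We have such an improvement unless both projections of $\mathcal P$ are all of $\{0,1\}^s$. In that case the span is the graph of a linear isometry that
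preserves $\{0,1\}^s$, which must permute the coordinates. So $\mathcal P=\{\sigma:\sigma_i=\sigma_{\pi(i)}\text{ for all }i\}$ for a matching $\pi$ of the
positive with the negative indices. If $\pi$ joins the two halves at $i$, then the type with support $\{i,\pi(i)\}$ gains a constant factor from $x_c$.
Otherwise $\pi$ matches the first half to itself. As the pattern is unpaired, some $i$ and $\pi(i)$ are distinguished by a vertex $v\in C'\cup Q$ or by some
$p\in[2j+1]$. We fix it and its type, at polynomial cost. The type with support $\{i,\pi(i)\}$ now gains a constant factor from the edge $cv$ or from $\rho_p$.
Markov's inequality completes the proof.
\end{proof}

We will refer to the following consequence as the \emph{pairing rule}. Let $x$ be fair, and consider a product of at most $4k_0$ sums
\[
 \sum_Sp_i(S,\ell_i)f_S(\ell_i)e^{\zeta_ix(S)}
\]
or their conjugates. Suppose that $|p_i|\le e^{o(w)}$, and that the $p_i$ depend on $S\cap C$ only through a common set of at most $y$ vertices.
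\emph{Then the expectation of the product equals the contribution of those tuples of sets that can be matched in equal pairs of opposite sign, up to an
error $e^{-\Omega(w)}$.} This remains true if we require certain sets in the tuple to be distinct, or replace $x$ by $-x$.

To see this, generate $x$ by making each non-zero entry deterministic with probability $2|\E x_c|$, and uniform otherwise. The probability that more than $y$ of these entries are
deterministic is at most $(2eR/y)^y=e^{-\omega(w)}$, whereas the sum of the moduli of all terms is $e^{O(w)}$. In the remaining cases we apply
Lemma~\ref{lem:pairing} with all $P_i$ empty.

\subsection{Rows from another graph}

The \emph{row} of $v\notin K$ is $r_v=(J_{vc})_{c\in W}$. We will have to test $G$ against rows of a different graph, so we need two estimates that hold for all rows at once.

Let $\Err^K$ be the part of $\Err$ in which all $O_i\supseteq V\setminus K$. It depends only on the $K$-data and on its arguments, which we restrict to $C$.
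If fewer than $2j+1$ arguments are listed, only those are used. Deleting $v\notin K$ from $S$ multiplies $f_S$ by $e^{-\zeta r_v(S\cap C')}$ and by a factor of modulus
$e^{\pm o(w)}$ that does not depend on $S\cap C'$. So the conclusion of Lemma~\ref{lem:pairing} implies that, for every $Q\subseteq V\setminus K$ with $|Q|\le2j+1$,
\begin{equation}\label{eq:truerows}
 \E_\rho\Err^K(r_Q,\rho)\le e^{-c_1w/2},
\end{equation}
where $r_Q=(r_v)_{v\in Q}$ and $\rho$ fills any of the remaining places. For disjoint $Q,U\subseteq V\setminus K$ with $|Q\cup U|\le2j$, call $(Q,U)$
\emph{$r$-exceptional} if
\[
 \Err^K(r,r_Q,r_U)>e^{-c_1w/4}\qquad\text{but}\qquad\E_\rho\Err^K(r,r_Q,\rho)\le e^{-c_1w/2},
\]
where $\rho$ consists of $|U|$ uniform vectors.

\begin{lemma}\label{lem:hitting}
W.h.p.\ there is no $r\in\{\pm\frac12\}^C$ with $\lceil n^\gamma\rceil$ $r$-exceptional pairs $(Q_i,U_i)$ in which the $U_i$ are disjoint from each other and from all the $Q_{i'}$.
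\end{lemma}
\begin{proof}
Fix the sets $Q_i$ and $U_i$, in one of $n^{O(n^\gamma)}$ ways, and let $U=\bigcup U_i$. Define $C^*$ as we defined $C$, but using $J(v,V\setminus U)$ for $v\notin U$ and an interval twice as
wide. Reveal all edges except those between $U$ and $C^*$. If $G$ is typical and $U\cap K=\emptyset$, then $C\subseteq C^*$ and $|C^*|\le w\log n$. Moreover the $K$-data is then
determined by $Z$, the revealed edges and the numbers $J(c,U)$ for $c\in C^*$. So there are at most $\exp(w\log^3n)$ possibilities for the $K$-data and $r$. For each of them,
by Markov's inequality and the independence of the unrevealed edges, all the pairs are exceptional with probability at most $\exp(-c_1wn^\gamma/4)$.
\end{proof}

The next lemma says that, on average over $x$, a row is correlated only with rows close to it.

\begin{lemma}\label{lem:far}
W.h.p.\ the following holds for every fair $x$ and every $r\in\{\pm\frac12\}^W$. Let $\cX$ be a family of sets of size at most $j$, none contained in $K$. Suppose that whenever
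$\{v\}\in\cX$, the rows $r$ and $r_v$ differ at more than $y$ vertices of $C$. Let $p$ and $p'$ depend only on $S\setminus C$ and $\ell$, and have modulus at most $n^{O(1)}e^{O(\beta t^+)}$.
Then, uniformly in $\ell$,
\[
 \E_x\Big[\sum_{X(S)\in\cX}p(S)f_Se^{-\zeta x(S)}\cdot\overline{\sum_{X(S')=\emptyset}p'(S')f_{S'}e^{-\zeta(x(S')+r(S'))}}\,\Big]
\]
is negligible.
\end{lemma}
\begin{proof}
Regard $E=S\triangle S'$ as a signed set, and put $J(c,E)=J(c,S\setminus S')-J(c,S'\setminus S)$. Fix $E$ and $S\setminus C$, and sum over the common part of $S$ and $S'$ in $C\setminus E$.
The quadratic phases cancel, leaving the linear phase $\phi_c=\theta(J(c,E)+r_c)$ at each $c\in C\setminus E$. By \eqref{eq:product}, (T2) and Lemma~\ref{lem:HS}, the total contribution of $E$ is at most
\begin{equation}\label{eq:Ebound}
 n^{O(1)}e^{tn^{-0.03}}\prod_{v\in E}c_2\sqrt{\lambda_v}\prod_{c\in E\cap C}|\E e^{-\zeta x_c}|\prod_{c\in C\setminus E}e^{-c_3\lambda_c(1-\cos\phi_c)},
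\end{equation}
where $c_2,c_3>0$ depend only on $b$. If $|E|=1$, then $E=\{v\}$ with $\{v\}\in\cX$. More than $y$ of the $\phi_c$ then equal $\pm\theta$, and $\lambda_c\ge\log^{-10}n$ on $C$, so \eqref{eq:Ebound} is negligible.

For $|E|\ge2$, we may assume as in the pairing rule that $x$ is uniform outside a set $Y$ of size at most $2y$. There are $e^{o(w)}$ choices of $Y$, and $|\E e^{-\zeta x_c}|\le\delta_0$ for $c\notin Y$. Put
\[
 \wt(E)=\delta_0^{|E\cap(C\setminus Y)|}\prod_{v\in E}c_2\sqrt{\lambda_v},\qquad g(\phi)=e^{-c_3e^{-b}(1-\cos\phi)}.
\]
It is enough to show, for fixed $\theta$ and $Y$, that the following has expectation $e^{-\Omega(w)}$ on the event that $G$ is typical:
\[
 \max_r\Big(\sum_{|E|\ge2}\wt(E)\prod_{c\in C_1\setminus E}g(\phi_c)\Big)^3\le\sum_{E_1,E_2,E_3}\ \prod_{i=1}^3\wt(E_i)\prod_{c\in C_1\setminus\bigcup E_i}\ \max_{r_c}\prod_{i=1}^3g(\phi_c^{(i)}).
\]
In each term we average over the edges from $C_1$ to at most two vertices. We take these two as $Q$ in \eqref{eq:viable}, and use the sets and activities of the witness. In the rest of
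this proof, implied constants depend only on $b$. By \eqref{eq:sums}, $\sum_E\wt(E)\le e^{O(\delta_0w)}$, and the terms in which some $E_i$ contains a sixth of $C_1$ contribute at most $e^{-w}$.
In the other terms, at least $|C_1|/2$ vertices $c$ appear in the product, and their factors are independent.

Suppose first that some $v$ lies in $E_1$ but not in $E_2$, say. The difference $\phi^{(1)}_c-\phi^{(2)}_c$ does not depend on $r_c$, and changing $J_{cv}$ changes it by $\pm\theta$. So with probability at least
$\frac12$ it is at distance at least $1$ from $2\pi\Z$. These terms contribute $e^{O(\delta_0w)-\Omega(w)}$.

Suppose now that the $E_i$ have the same support. Varying the edges from $c$ to two of its vertices gives three consecutive values of $J(c,E_1)$. As $\theta$, $2\theta$ and $3\theta$ are at distance more than $\delta_0$ from $2\pi\Z$,
one of these values puts $\phi_c^{(1)}$ at distance at least $\delta_0/2$ from $2\pi\Z$ for both choices of $r_c$. This gains a factor $e^{-\Omega(\delta_0^2w)}$, while these terms have total weight $e^{O(\delta_0^3w)}$.
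Both cases are $e^{-\Omega(\delta_0^2w)}$ when $\delta_0$ is small.
\end{proof}

Call $G$ \emph{regular} if it is typical and satisfies the conclusions of Lemmas~\ref{lem:pairing}, \ref{lem:hitting} and~\ref{lem:far}.

\subsection{Orthogonality}

We now remove the average over $x$, by using the edges between $C$ and a vertex of $H^+$ as the fair vector.

\begin{lemma}\label{lem:orth}
Let $\cA$ and $\cB$ be families of subsets of $V\setminus W$ of size at most $j$, chosen as a function of $F,W,K,H^+,Z$ and $(h_v)_{v\notin W}$, and let $d\in\{0,\pm1\}$. The probability that $G$ is regular and
\[
 \Big|\langle\widehat\cA,e^{d\zeta}\widehat\cB\rangle-\sum_{X(S)\in\cA\cap\cB}\langle f_S,e^{d\zeta}f_S\rangle\Big|>n^\gamma\sqrt{\lambda(\cA)\lambda(\cB)/m}
\]
is at most $n^{-100}$.
\end{lemma}
\begin{proof}
Split both families according to $X\cap Z$. Since $|Z|=2j+1$, for each of the boundedly many pairs of parts there is $z\in Z$ that belongs to all the sets $S$ involved.

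Fix $z$, and reveal all edges except those between $z$ and the set $C_z$ from the proof of Lemma~\ref{lem:typical}. The unrevealed edges form a fair vector $x$. All regular extensions with $z\in H^+$ have the same
$F,W,K,C,H^+$ and $(h_v)_{v\notin W}$. Once $Z\ni z$ is fixed they also have the same $\Xi_\eta$. Take one such extension $G_*$, with vector $x_*$. For $S\ni z$,
\[
 f_S=f^*_Se^{\zeta(x(S)-x_*(S))}=p(S)f^*_{S\setminus\{z\}}e^{\zeta x(S)},
\]
where $p$ does not depend on $S\cap C_z$ and has modulus $e^{o(w)}$. So the pairing rule for $G_*$ applies to the $2k_0$th absolute moment of $\sum_{S\ne S'}\langle f_S,e^{d\zeta}f_{S'}\rangle$.

A matching of the $4k_0$ sets arranges the $2k_0$ inner products into cycles, each of length at least $2$ as $S\ne S'$. The sum over a cycle of length $l$ is at most the $l$th power of the Frobenius norm of the matrix
$(|\langle f_S,e^{d\zeta}f_{S'}\rangle|)$. By \eqref{eq:mass}, \eqref{eq:bessel}, Lemma~\ref{lem:spread} and H\"older's inequality, the moment is therefore $O((\lambda(\cA)\lambda(\cB)/m)^{k_0})$. Negligible terms are absorbed,
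as every $\lambda_X$ is at least $n^{-O(1)}$. Now use Markov's inequality and sum over $z$.
\end{proof}

For a partition $P$ of $V$, let $e(P)$ be the number of edges inside its parts. If $G$ is connected, with Tutte polynomial $T_G$, then~\cite{BO}
\[
 \sum_Pq(q-1)\cdots(q-|P|+1)\,u^{e(P)}=q(u-1)^{n-1}\,T_G\Big(\frac{q+u-1}{u-1},u\Big).
\]
So $T_G$ determines the number of partitions with given $|P|$ and $e(P)$. Let $f_P$ be given by the formula for $f_S$, with $n+1-|P|$ in place of $|S|$ and $e(P)$ in place of $e(S)$.

\begin{lemma}\label{lem:errors}
W.h.p., $\big\|\sum_{|X(S)|>j}f_S\big\|\le n^{-40b}$, and $\big\|\sum_{|P|\le t^++1}f_P-\sum_Sf_S\big\|$ is negligible.
\end{lemma}
\begin{proof}
Sets disjoint from $H^+$ contribute negligibly by \eqref{eq:product} and \eqref{eq:tail}. Split any other $f_S$ as $\sum_{z\in S\cap H^+}f_S/|S\cap H^+|$, and for each $z$ resample as in the previous proof.
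Now $\Xi_\eta$ may change, but only by a factor $1+o(1)$ between regular extensions, by (T4). The pairing rule with two factors shows that the mean square norm of a sum $\sum p(S)f_S$ over sets containing $z$ is
$O(\sum|p(S)|^2\nu(S))$, up to a negligible term. With \eqref{eq:mass} and Markov's inequality this proves the first claim. Applied to a sum over $Y$ with weights $n^{-2|Y|}$, it also shows that w.h.p.
\begin{equation}\label{eq:Y}
 \Big\|\sum_{T\supseteq Y}f_S\Big\|\le n^{|Y|+3}\qquad\text{for all }Y\subseteq V\text{ with }|Y|\le y.
\end{equation}

Let $S$ be a largest part of $P$, and let $i=|T|-(|P|-1)$. If $i=0$ then $f_P=f_S$. If $i>n/10$ then $e(P)\le0.9n^2/4+O(n^{3/2})$ by (T2), so $|f_P|\le e^{-\Omega(\beta n^2)}$, which beats the number of partitions.

Suppose that $1\le i\le n/10$. Then $e(P)-e(S)\le\binom{i+1}2$, while $\frac12\binom{|S|+i}2-\frac12\binom{|S|}2\ge0.44\,in$. Hence $|f_P|\le e^{-\beta in/6}|f_S|$, where $\beta n\ge\sqrt n$. If $i>y/2$ this beats the number of such partitions, which is at most $n^{2(t^++i)}$.
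If $i\le y/2$, fix the parts other than $S$ that are not singletons. There are at most $n^{4i}$ ways to do so, and their union $Y$ has size at most $2i$. Now $f_P/f_S$ depends on $S$ only through $|S|$, and sets of different sizes are orthogonal over $\omega$.
So by \eqref{eq:Y} these partitions contribute at most $n^{6i+3}e^{-\beta in/6}$ in norm.
\end{proof}

\section{Reconstruction}\label{sec:recon}

\subsection{Levels}

A \emph{level} is a number $\tau=n^{-i\gamma}$ with $i\ge0$ an integer and $\tau\ge n^{-b(1-a+3\eps)}$. When $a=0.4$ we allow all $\tau=n^{-i\gamma}\ge n^{-3b}$. There are boundedly many levels. At level $\tau$, a vertex is \emph{discovered} if it lies in $K$ or has $\lambda_v\ge\tau$.
A pair of discovered vertices outside $W$ is \emph{known} if it lies in $K$ or has $\lambda_u\lambda_v\ge\tau p_1$. The \emph{residual} $\cR$ is the family of sets $X\subseteq V\setminus W$ with $|X|\le j$ that contain an undiscovered vertex or a pair that is not known.

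\begin{lemma}\label{lem:residual}
If $G$ is typical, then $\lambda(\cR)\le\tau p_1mn^{-0.003}$ at every level.
\end{lemma}
\begin{proof}
By \eqref{eq:sums}, $\lambda(\cR)$ is at most twice $\sum_{\lambda_v<\tau}\lambda_v+\sum_{\lambda_u\lambda_v<\tau p_1}\lambda_u\lambda_v$. For $a=0.4$ this is $O(n^2\tau p_1)$, while $m=n^{2.18-5/b}$.
Otherwise put $s=(3a-1)/b$. By (T1), $\sum_v\lambda_v^s\le tn^{(1-a)^2/4+o(1)}$. The two sums are at most $\tau^{1-s}\sum\lambda_v^s$ and $(\tau p_1)^{1-s}(\sum\lambda_v^s)^2$, so by \eqref{eq:sizes}
\[
 \lambda(\cR)\le\tau p_1\,t^2\,n^{(1-a)(5a-1)/2+8\eps}.
\]
Finally $(1-a)(5a-1)/2$ is at most $0.4$, and it is less than $\frac32(1-a^2)$ by $(1-a)(2-a)\ge0.005$.
\end{proof}

The \emph{label} of $v\notin K$ is $\lab_v=(h_v,r_v)$. Two graphs \emph{agree to level $\tau$} if they have the same $K$-data and the same number of edges, and there is a bijection between their discovered vertices that fixes $K$, preserves labels, and preserves adjacency on known pairs.
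In that case the sums of the $f_S$ with $|X(S)|\le j$ and $X(S)\notin\cR$ are the same in both graphs, since $J((B\triangle X)\cup I)$ is determined by $J(B)$, the $h_v$ for $v\in X\cup I$, and the edges within $X\cup I$.

\subsection{Finding new vertices}

For a possible label $\lab=(h,r)$, a set $I\subseteq W$ and a helper $u$, put
\[
 g_\lab(I)=\exp\big(-\zeta(h+r(I))-(\beta aD+\eta_2)/2-\ii\omega\big),\qquad\Phi_u(\lab)=\sum_{I\subseteq W}f_{(B\setminus\{u\})\cup I}\,g_\lab(I).
\]
We also allow a null label, with $g_\emptyset=0$. These vectors depend only on $\lab$, the $K$-data and $e(G)$. For $v\notin K$, the sum of the $f_S$ with $X(S)=\{u,v\}$ is $e^{\zeta J_{uv}}\Phi_u(\lab_v)$. Our test statistic is
\[
 \cS_G(\lab,\lab')=\frac1M\sum_{u\in H}\operatorname{cut}\Big(\frac{\re\langle\widehat\cR,\Phi_u(\lab)-\Phi_u(\lab')\rangle}{\tau p_1}\Big),
\]
where $\operatorname{cut}$ is the nearest-point map from $\R$ to $[-n^{\kappa/2},n^{\kappa/2}]$. We will compare it with the Hermitian form
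\[
 \Gamma(g,g')=\frac1\tau\,\E_\ell\Big[\chi(\eta)\cos(\theta/2)\sum_{I\subseteq W}\mu_\eta(B\cup I)\,g(I)\overline{g'(I)}\Big],\qquad\chi(\eta)=e^{-\eta_1(\Delta+\eps/b)-\eta_2}.
\]
Here $\chi$ is chosen so that deleting a helper from a good set multiplies its weight by $p_1\chi(\eta)(1+O(n^{-2\gamma}))$.

For distinct labels $\lab=(h,r)$ and $\lab'=(h',r')$, let $E=\{c\in W:r_c\ne r'_c\}$ and consider the integer $d(I)=h-h'+r(I)-r'(I)$. With $I_*=\{c\in W:\xi_c<a\}$, define
\[
 \delta=\min\Big\{1,\ \sum_{c\in E}\lambda_c+1_{d(I_*)\ne0}\Big\}.
\]
If $\lab'=\emptyset$ we put $\delta=1$, $E=\emptyset$ and $d\equiv1$. Since $|W|p_0<1$, we always have $\delta\ge(|E|+1)p_0/2$.

\begin{lemma}\label{lem:signal}
Let $G$ and $G'$ be typical and agree to level $\tau$. Let $v$ be undiscovered in $G$, and let $\lab'\ne\lab_v$ be null or the label of an undiscovered vertex of $G'$. Then, uniformly in $\eta$, the sets $B\cup I$ with $d(I)\ne0$ have $\mu_\eta$-measure $\Theta(\delta)$. Moreover
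$\Gamma(g_{\lab_v}-g_{\lab'},g_{\lab_v}-g_{\lab'})=\Omega(\delta\lambda_v/\tau)$.
\end{lemma}
\begin{proof}
A vertex $c$ lies in $I\triangle I_*$ with probability $O(\lambda_c)$, which gives the upper bound. It also gives the lower bound when $d(I_*)\ne0$ and $\sum_E\lambda_c$ is small. In the other cases choose $E'\subseteq E$ with $\sum_{E'}\lambda_c=\Omega(\delta)$, such that either
$|E'|=1$ or this sum is small. With probability $\Omega(1)$, $I$ agrees with $I_*$ on $E'$. For each such $I$, either $d(I)\ne0$, or $d(I\triangle\{c\})\ne0$ for all $c\in E'$. The latter sets are distinct and have relative weights $\Theta(\lambda_c)$, which gives the lower bound.

For good $B\cup I$ we have $|g_{\lab_v}(I)|^2=\Theta(\lambda_v)$. The last claim follows, because $\E_\theta|1-e^{\zeta d}|^2\ge\E_\theta\sin^2(\theta d)=\Omega(1)$ for every non-zero integer $d=O(n)$.
\end{proof}

\begin{lemma}[Helper Lemma]\label{lem:helper}
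W.h.p.\ the following hold for every level $\tau$ and every regular graph $G'$ that agrees with $G$ to level $\tau$.
\begin{enumerate}[label=(\roman*)]
\item Let $v$ be undiscovered in $G$. Let $\lab'\ne\lab_v$ be null, or the label of an undiscovered vertex of $G'$ whose row differs from $r_v$ at no more than $y$ vertices of $C$. Then
\[
 \big|\cS_G(\lab_v,\lab')-\re\Gamma(g_{\lab_v},g_{\lab_v}-g_{\lab'})\big|\le\delta n^{-3\gamma/2}.
\]
\item Let $\lab'$ be the label of an undiscovered vertex of $G'$ whose row differs at more than $y$ vertices of $C$ from the row of every undiscovered vertex of $G$. Then $|\cS_G(\lab',\emptyset)|\le n^{-3\gamma/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $s_u$ for the vector against which $\widehat\cR$ is tested, and put $\delta=1$ in case (ii).

\emph{Step 1: splitting the residual.} Choose $u\in H$ uniformly. Choose disjoint random subsets $H_0,\dots,H_j$ of $H\setminus\{u\}$, with independent uniform sizes in $[M/(4j+4),M/(2j+2)]$. For each non-empty $A\subseteq\{0,\dots,j\}$ let $U=U_A$ be the set of helpers outside
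$\{u\}\cup\bigcup_{i\in A}H_i$. Put
\[
 \cR_U=\{X\in\cR:X\cap H\subseteq U\cup\{u\}\},\qquad Y_U=\re\langle\widehat\cR_U,s_u\rangle/(\tau p_1).
\]
Every $X\in\cR$ misses some $H_i$, so by inclusion--exclusion
\begin{equation}\label{eq:ie}
 \re\langle\widehat\cR,s_u\rangle/(\tau p_1)=\sum_{A\ne\emptyset}(-1)^{|A|+1}Y_{U_A}.
\end{equation}
Note that $|U|$ takes each value with probability $O(1/M)$, that $(u,U)$ is uniform given $|U|$, and that $|H\setminus U|=\Omega(M)$.

Write $\widehat\cR_U=\phi+\phi_u$, where $\phi_u$ collects the terms with $u\in X$. By Lemma~\ref{lem:orth} and Markov's inequality, w.h.p.\ $G$ is regular and
\begin{equation}\label{eq:phi}
 \|\phi\|^2=O(\lambda(\cR))\quad\text{except with probability $n^{-3}$ over the choice of }(u,U).
\end{equation}
From now on we consider only graphs with these two properties.

View the entries $J_{uc}$ with $u\in H$ and $c\in C$ as a matrix. Fix its column sums and all edges outside it. Then $Y_U$ depends only on the rows of this matrix indexed by $U\cup\{u\}$, and $\phi$ depends only on those indexed by $U$. This is because all other helpers belong to every set $S$ involved.
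Let $\Prb_0$ be the uniform distribution on matrices with the given column sums. Under $\Prb_0$, given the rows in $U$, the row $x$ of $u$ has independent entries with means $J(c,H\setminus U)/|H\setminus U|$. So $x$ is fair, by \eqref{eq:H}.

\emph{Step 2: a fresh row.} Fix $G$, $G'$ and a pair $(u,U)$ satisfying the bound in \eqref{eq:phi}, and replace the row of $u$ by this random vector $x$. We claim that
\begin{equation}\label{eq:null}
 \E_xY_U^2=O(\delta n^\gamma),\qquad\E_xY_U=\Gamma_u+O(\delta n^{-2\gamma}).
\end{equation}
Here $\Gamma_u=0$ in case (ii). In case (i), $\Gamma_u$ is defined as $\re\Gamma(g_{\lab_v},g_{\lab_v}-g_{\lab'})$, but with $e^{\zeta J_{uv}}$ in place of $\cos(\theta/2)$.

For $S\ni u$, the new value of $f_{S\setminus\{u\}}$ is $f_Se^{-\zeta x(S)}$ times a factor that does not depend on $S\cap C$. So the pairing rule for $G$ applies to $\phi_u$. In case (i) it also applies to $s_u$, whose terms are multiples of those with $X(S)=\{v\}$, by factors depending on $S\cap C$ only through $E\cap C$.
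In case (ii) the pairing rule for $G'$ applies to $s_u$.

Write $s_u=\sum_Ie_I$. Only sets with $d(I)\ne0$ contribute. By Lemma~\ref{lem:signal}, the sum $\sum_I\|e_I\|^2$ has all its fixed moment norms of order at most $\tau p_1\delta$. Apply Lemma~\ref{lem:spread} and \eqref{eq:bessel} to the two labels separately, each in its own graph. If $E\cap C=\emptyset$ we include the condition $d(I)\ne0$ in $q$;
otherwise $\delta\ge n^{-o(1)}$ and we may drop it. This gives
\begin{equation}\label{eq:testbessel}
 \sum_I|\langle\phi',e_I\rangle|^2\le\Pi'\|\phi'\|^2\quad\text{for all }\phi',\qquad(\E_x\Pi'^2)^{1/2}\le n^{o(1)}\tau p_1\delta/m.
\end{equation}
Since $\phi$ does not depend on $x$, the pairing rule with one factor shows that $\E_x\langle\phi,s_u\rangle$ is negligible. With two factors, \eqref{eq:testbessel} and Lemma~\ref{lem:residual}, it shows that $\E_x|\langle\phi,s_u\rangle|^2\le\delta(\tau p_1)^2$.

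It remains to treat $\phi_u$. As $\lambda_u\ge p_1$, every pair of $u$ and a discovered vertex outside $W$ is known. So each $X$ appearing in $\phi_u$ has $X\setminus\{u\}\in\cR$, and $\phi_u$ has total weight $O(p_1\lambda(\cR))$.

In case (i), the paired terms in $\E_x\langle\phi_u,s_u\rangle$ are those with $X=\{u,v\}$ and the same $I$ on both sides. By Lemma~\ref{lem:signal} and the choice of $\chi$, their real part is $\tau p_1(\Gamma_u+O(\delta n^{-2\gamma}))$. In $\E_x|\langle\phi_u,s_u\rangle|^2$ there are two matchings. The one within the inner products contributes $O(\delta\tau p_1)^2$.
The one between them contributes at most $\delta(\tau p_1)^2$, by \eqref{eq:testbessel} and Lemma~\ref{lem:residual}. This proves \eqref{eq:null} in case (i).

In case (ii), let $r$ be the row in $\lab'$. Then $\E_x\langle\phi_u,s_u\rangle$ is negligible by Lemma~\ref{lem:far}, as the only singletons in $\cR$ are undiscovered vertices. For the second moment, consider the sets $Q\subseteq V\setminus K$ with $|Q|\le2j$ and $\Err^K(r,r_Q)>e^{-c_1w/4}$.
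The discovered vertices of $Q$ have the same rows in $G'$, and $r$ is the row of another vertex of $G'$. By \eqref{eq:truerows} for $G'$, the set $Q$ contains an undiscovered vertex, and its discovered and undiscovered parts form an $r$-exceptional pair. Take a maximal family of such sets with disjoint undiscovered parts.
By Lemma~\ref{lem:hitting}, this gives a set $V_0$ of $O(n^\gamma)$ undiscovered vertices that meets every such $Q$.

Split $\phi_u=\phi^0+\phi^1$, where $\phi^1$ collects the terms in which $X$ meets $V_0$. For $\phi^0$ all the relevant values of $\Err^K$ are small, with $r$ and the rows of $X\setminus K$ as the vectors $\rho_p$. So only paired terms matter in $\E_x|\langle\phi^0,s_u\rangle|^2$. The only matching is the one between the inner products, and it contributes at most $(\tau p_1)^2$ as before.
The part $\phi^1$ has weight $O(n^\gamma\tau p_1)$. The pairing rule, in $G$ and in $G'$ respectively, gives
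\[
 \E_x|\langle\phi^1,s_u\rangle|^2\le\big(\E_x\|\phi^1\|^4\,\E_x\|s_u\|^4\big)^{1/2}=O\big(n^\gamma(\tau p_1)^2\big).
\]
This completes the proof of \eqref{eq:null}. By \eqref{eq:H}, the average of $e^{\zeta J_{uv}}$ over $u$ is $\cos(\theta/2)+O(n^{-0.004})$. So the average $\bar\Gamma$ of the $\Gamma_u$ is within $O(\delta n^{-2\gamma})$ of the value claimed for $\cS_G$.

\emph{Step 3: the actual rows.} Fix $C$, $H$ and $Z$, the column sums, and the edges outside the matrix. Suppose that some regular graph is consistent with these choices. They then determine $F$, $W$, $K$, all labels, $\cR$, $\Xi_\eta$, $\delta$ and the $\Gamma_u$. We use these fixed values for all matrices.

Fix a level and a candidate, that is, a pair $(v,\lab')$ in case (i) or a label $\lab'$ in case (ii). Put $A_0=10(|E|+1)\log n$ in case (i) and $A_0=2|W|$ in case (ii). By \eqref{eq:sizes},
\[
 A_0/M\le\delta n^{-\kappa+o(1)}.
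\]
Let $\cB$ be the set of matrices for which $G$ is regular, satisfies \eqref{eq:phi}, and has $\cS_G$ too large for this candidate and some permitted $G'$. Suppose that $\Prb_0(\cB)\ge e^{-A_0}$. Then $\Prb_1=\Prb_0(\cdot\mid\cB)$ has relative entropy at most $A_0$ with respect to $\Prb_0$.
Apply the chain rule to the rows in a uniformly random order. By the properties of $(u,U)$ from Step 1, the relative entropy of row $u$ given the rows in $U$ is $O(A_0/M)$ on average.

Under $\Prb_1$ the rows in $U$ come from a graph to which Step 2 applies, so \eqref{eq:null} holds except with probability $n^{-3}$ over $(u,U)$. Apply Lemma~\ref{lem:entropy} with $L=2^{-j-1}n^{\kappa/2}$, and average. We get
\[
 \Prb_1(|Y_U|>L)\le\delta n^{-\kappa+2\gamma},\qquad\E_1\big[Y_U1_{|Y_U|\le L}\big]=\bar\Gamma+O(\delta n^{-2\gamma}).
\]
If $|Y_{U_A}|\le L$ for all $A$, then $\operatorname{cut}$ does not change \eqref{eq:ie}. The coefficients in \eqref{eq:ie} sum to $1$, so $\E_1\cS_G=\bar\Gamma+O(\delta n^{-2\gamma})$. This contradicts the definition of $\cB$. Hence $\Prb_0(\cB)<e^{-A_0}$, and the same holds when $\cS_G$ is too small.

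There are at most $n^{e+4}$ candidates with $|E|=e$ in case (i), and at most $n^22^{|W|}$ in case (ii). So the total conditional probability of failure is $o(1)$. Finally, we must sum over the choices made at the start of this step. If they are consistent with a regular graph, then with $\Prb_0$-probability at least $\frac12$ the degrees of the helpers change by only $O(R)$.
No other degree changes, so the resulting graph has the prescribed $C$ and $H^+$. Thus summing over these choices costs at most a factor $2$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:counts} and~\ref{thm:tutte}}

Call two graphs \emph{equivalent} if they have the same numbers $N_G(k,z)$ for $k\ge n-n^{0.85}$, when proving Theorem~\ref{thm:counts}, or the same Tutte polynomial, when proving Theorem~\ref{thm:tutte}.
Call $G$ \emph{readable at $a$} if, for at least two thirds of the choices of $Z$, it is regular and satisfies the conclusions of Lemmas~\ref{lem:errors} and~\ref{lem:helper}, as well as the estimate of Lemma~\ref{lem:orth} for the polynomially many pairs of families used below.
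This property is invariant under isomorphism and holds w.h.p.

\begin{lemma}\label{lem:stage}
Let $G$ and $G'$ be equivalent and readable at $a$. Suppose that they have the same set $K$, the same graph on $K$ and the same degrees on $K$. Then, for some $Z$, they agree to every level.
\end{lemma}
\begin{proof}
Choose a set $Z$ that works for both graphs. They agree to level $1$. Suppose that they agree to level $\tau$, and write $\cR'$ for the residual of $G'$. Since $t^+\le n^{0.85}$, equivalence together with \eqref{eq:tail} and Lemma~\ref{lem:errors} gives
\begin{equation}\label{eq:same}
 \|\widehat\cR-\widehat{\cR'}\|\le n^{-39b}.
\end{equation}
The vectors $\Phi_u$ tested below have norm $O(1)$ by Lemma~\ref{lem:orth}. So $\cS_G$ and $\cS_{G'}$ differ by at most $n^{-30b}$.

\emph{New vertices.} Let $v\notin K$ be a vertex of $G$ with $\tau n^{-\gamma}\le\lambda_v<\tau$. Suppose that no undiscovered vertex of $G'$ has a row within distance $y$ of $r_v$ on $C$. Then $\cS_G(\lab_v,\emptyset)=\Omega(n^{-\gamma})$ by Lemmas~\ref{lem:signal} and~\ref{lem:helper}(i).
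But $|\cS_{G'}(\lab_v,\emptyset)|\le n^{-3\gamma/2}$ by Lemma~\ref{lem:helper}(ii) for $G'$, a contradiction. So there is such a vertex, with label $\lab'$, say. If $\lab'\ne\lab_v$, apply Lemma~\ref{lem:helper}(i) in both graphs. As $\cS$ is antisymmetric,
\[
 \cS_G(\lab_v,\lab')-\cS_{G'}(\lab_v,\lab')=\Gamma(g_{\lab_v}-g_{\lab'},g_{\lab_v}-g_{\lab'})+O(\delta n^{-3\gamma/2})=\Omega(\delta n^{-\gamma}),
\]
which is again a contradiction. So $\lab_v$ occurs in $G'$, and the same holds with the graphs exchanged. Distinct vertices of one graph have distinct labels, by Lemma~\ref{lem:orth} for the families $\{\{v\}\}$. The bijection therefore extends to all vertices discovered at level $\tau n^{-\gamma}$.

\emph{New pairs.} Let $uv$ be a pair that is known at level $\tau n^{-\gamma}$ but not at level $\tau$. Let $\cA=\{\{u,v\}\}\subseteq\cR$, and let $\cA'$ be its counterpart in $G'$. If the adjacencies differ, then $\widehat{\cA'}=e^{\pm\zeta}\widehat\cA$. Put $s=\widehat\cA-\widehat{\cA'}$.
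As $|1-e^{\pm\zeta}|\ge1$, Lemma~\ref{lem:orth} and \eqref{eq:mass} give $\|s\|^2=\Theta(\lambda_u\lambda_v)$. On the other hand, by \eqref{eq:same} and Lemma~\ref{lem:orth} in both graphs,
\[
 \|s\|^2\le|\langle\widehat\cR-\widehat\cA,s\rangle|+|\langle\widehat{\cR'}-\widehat{\cA'},s\rangle|+O(n^{-39b})=O\Big(n^\gamma\sqrt{\lambda_u\lambda_v\cdot\tau p_1n^{-0.003}}\Big),
\]
where we used Lemma~\ref{lem:residual}. This is impossible, since $\lambda_u\lambda_v\ge\tau p_1n^{-\gamma}$. So the graphs agree to the next level.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:counts} and~\ref{thm:tutte}]
Let $\mathcal G$ be the class of graphs on $[n]$ that are readable at each of $a=0.995,\,0.995-\eps,\dots,0.4$, and that have the following two properties.
\begin{enumerate}[label=(\alph*)]
\item Every set of $q\le2n/3$ vertices sends at least $0.9n$ edges to its complement if $q\ge2$, and at least $1.4n$ if $q\ge3$.
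\item For distinct pairs of vertices of height at least $0.97$, the two sums of degrees differ by at least $2$.
\end{enumerate}
The first property holds w.h.p.\ by the Chernoff bound. For the second, each vertex has height at least $0.97$ with probability at most $n^{-0.94}$, and boundedly many degrees are asymptotically independent in this range. So the expected number of violations is at most $n^{4\cdot0.06-1/2+o(1)}$.
Thus w.h.p.\ $G\in\mathcal G$.

We claim that equivalent graphs $G,G'\in\mathcal G$ are isomorphic. They have the same multiset of degrees $d(v)$, and the same multiset of values $d(u)+d(v)-1_{uv\in E(G)}$. For Theorem~\ref{thm:counts} this comes from $k\ge n-2$. For Theorem~\ref{thm:tutte} it comes from (a), by looking at the partitions into two and three parts that cut fewest edges.
By (b), the vertices of height at least $0.99$ have distinct degrees, and two of them are adjacent exactly when $d(u)+d(v)$ is missing from the second multiset. So, after relabelling $G'$, the hypothesis of Lemma~\ref{lem:stage} holds for $a=0.995$.

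Suppose that it holds for some $a>0.4$. Then the graphs agree to a level $\tau\le n^{-b(1-a+2\eps)}$. Every vertex $v$ with $-h_v/D\ge a-\eps-3/b$ is discovered at this level. All pairs among those outside $W$ are known, including the pairs that meet $F$, since heights are at most $1+\eps/10$.
The bijection therefore preserves the edges among these vertices, and also their degrees, as $J(v,V)=h_v+J(v,F\cup W)$. They include all vertices of height at least $a-\eps-2/b$. So, after relabelling again, the hypothesis holds for $a-\eps$.

We eventually reach $a=0.4$. Here every activity is at least $n^{-1.41b}$, so at the last level every vertex is discovered and every pair outside $W$ is known. The bijection is then an isomorphism, which proves the claim.

Finally we remove the assumption that $G'\in\mathcal G$. The class $\mathcal G$ is closed under isomorphism, and almost all labelled and almost all unlabelled graphs are asymmetric~\cite{ER}. So all but $o(2^{\binom n2}/n!)$ isomorphism classes belong to $\mathcal G$. By the claim, each remaining class is equivalent to at most one class in $\mathcal G$.
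Hence only $o(2^{\binom n2})$ labelled graphs are equivalent to a graph not isomorphic to them.
\end{proof}

\appendix
\section{Technical tools}

The two lemmas below are standard. The first bounds a characteristic function in the presence of a weak quadratic interaction.

\begin{lemma}\label{lem:HS}
Let $\sigma\in\{0,1\}^d$ have independent entries with variances $v_c$. Let $N$ be a real symmetric matrix with $\|N\|\le1$, and let $u,\phi\in\R^d$. Then
\[
 \big|\E\exp\big(\tfrac12\sigma^{\mathsf T}N\sigma+\langle u,\sigma\rangle+\ii\langle\phi,\sigma\rangle\big)\big|\le e^{O(\|u\|_1+d\sqrt{\|N\|})}\prod_ce^{-v_c(1-\cos\phi_c)}.
\]
\end{lemma}
\begin{proof}
We have $|\E e^{\ii\phi_c\sigma_c}|^2=1-2v_c(1-\cos\phi_c)$. As $e^{-v_c(1-\cos\phi_c)}\ge e^{-1/2}$, it follows that $|\E e^{(u_c+\ii\phi_c)\sigma_c}|\le e^{2|u_c|-v_c(1-\cos\phi_c)}$. This settles the case $N=0$.
In general we may add $\|N\|\mathrm{Id}$ to $N$, at the cost of changing each $u_c$ by $\|N\|/2$, and so assume $N\succeq0$. Then $e^{\sigma^{\mathsf T}N\sigma/2}=\E e^{\langle g,\sigma\rangle}$ for a centred Gaussian vector $g$ with covariance $N$.
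Finally, $\E e^{2\|g\|_1}\le e^{O(d\sqrt{\|N\|})}$ by Gaussian concentration.
\end{proof}

The second transfers a mean from one measure to a nearby one.

\begin{lemma}\label{lem:entropy}
Suppose that $\Prb_1$ has relative entropy at most $h$ with respect to $\Prb_0$, and that $\E_0Y^2\le v$. Then for every $L>0$,
\[
 \Prb_1(|Y|>L)=O(v/L^2+h),\qquad\big|\E_1[Y1_{|Y|\le L}]-\E_0Y\big|=O\big(v/L+\sqrt{vh}+Lh\big).
\]
\end{lemma}
\begin{proof}
The densities satisfy $\int(\sqrt{q_1}-\sqrt{q_0})^2\le h$. So for bounded $g$, the triangle inequality and Cauchy--Schwarz give
\[
 \sqrt{\E_1g^2}\le\sqrt{\E_0g^2}+\|g\|_\infty\sqrt h,\qquad|\E_1g-\E_0g|\le\sqrt h\,\big(\sqrt{\E_0g^2}+\sqrt{\E_1g^2}\big).
\]
Apply these to $g=1_{|Y|>L}$ and $g=Y1_{|Y|\le L}$, and note that $\E_0|Y|1_{|Y|>L}\le v/L$.
\end{proof}

\end{document}
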